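\documentclass[reqno]{amsart}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},textwidth=420pt,heightrounded]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\var}{\vartheta}
\newcommand{\trop}{\mathrm{trop}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
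\DeclareMathOperator{\Tr}{Tr}

\title{Intrinsic mirror symmetry for character varieties of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
For every $N$ and every closed surface of genus at least three, we prove that the Gross--Siebert intrinsic mirror of the twisted $SL(N,\C)$ character variety is the identity component of the $PGL(N,\C)$ character variety. The isomorphism is equivariant for the mapping class group. It expresses counts of rational curves on the first variety as constant terms of products of functions on the second.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Intrinsic mirror symmetry for twisted character varieties}

We work over $\C$. Consider a log Calabi--Yau pair $(Y,D)$ with maximal boundary and affine interior $U=Y\setminus D$. Gross and Siebert \cite{GS1,GS2} use punctured Gromov--Witten invariants to define a commutative algebra $R_{(Y,D)}$ over the monoid ring of effective curve classes. It has a basis of \emph{theta functions} $\var_p$, indexed by the set $U^\trop(\Z)$ of integral tropical points of $U$, and its spectrum is the \emph{intrinsic mirror family}.

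We compute this algebra for the character varieties considered by Hausel and Thaddeus \cite{HT}. Let $S$ be a closed oriented surface of genus $g$, let $G=SL(N,\C)$, and let $\zeta$ be a primitive $N$-th root of unity. The \emph{twisted character variety}
\[
U=\Big\{(A_1,B_1,\dots,A_g,B_g)\in G^{2g}\ \Big|\ \prod_{i=1}^g[A_i,B_i]=\zeta\Big\}\Big/PGL(N,\C)
\]
is smooth, affine and symplectic. On the Langlands dual side, let
\[
M\subset \Hom(\pi_1(S),PGL(N,\C))/\!/PGL(N,\C)
\]
be the connected component of the trivial representation. Both varieties have dimension $d=(2g-2)(N^2-1)$.

We call a normal crossings compactification $(Y,D)$ of $U$ \emph{admissible} if $D$ is the support of an effective ample divisor and the standing assumptions of \cite{GS2} hold; see Definition \ref{def_adm}. Such compactifications exist by Lemma \ref{lem_compact}. We write $R_{(Y,D)}|_{t=1}$ for the $\C$-algebra obtained by setting all curve class monomials equal to $1$, and $\langle f\rangle$ for the coefficient of $\var_0=1$ in an element $f$.

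\begin{thm}\label{thm_intro}
Let $g\geq 3$ and $N\geq 2$, and let $(Y,D)$ be an admissible compactification of $U$. There is an isomorphism of algebras
\[
R_{(Y,D)}|_{t=1}\simeq \C[M]\,.
\]
The resulting basis $(\var_p)_{p\in U^\trop(\Z)}$ of $\C[M]$ does not depend on $(Y,D)$, and $\varphi\cdot\var_p=\var_{\varphi(p)}$ for every mapping class $\varphi$ of $S$. The pairing $(f,f')\mapsto\langle ff'\rangle$ is non-degenerate.
\end{thm}

The group $\Pic(U)$ is torsion, so little is lost by setting $t=1$.

\begin{cor}\label{cor_family}
Over the torus $\Spec\C[N_1(Y)]$ of curve classes, the intrinsic mirror family of $(Y,D)$ becomes the constant family with fiber $M$ after base change by a surjective homomorphism of tori.
\end{cor}

Thus the mirror of the smooth variety $U$ is singular, and it does not depend on $\zeta$.

\subsection{Mirror symmetry and Langlands duality}

Character varieties of Langlands dual groups are expected to be mirror to each other because their Hitchin fibrations are dual \cite{DP,HT}. The equality of stringy Hodge numbers predicted in \cite{HT} for the Higgs moduli spaces is proved in \cite{GWZ}. Bousseau and Chattopadhyay conjecture that the intrinsic mirror construction itself produces the dual character variety \cite[Conjecture 1.3]{BC}. They establish this in rank one for the once-punctured torus, and they observe that the rank one case of the four-punctured sphere follows from \cite{B,GHKS}. These character varieties have dimension two.

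For a closed surface, the untwisted $SL(N,\C)$ character variety is singular and the construction of \cite{GS1} does not apply to it. Its standard smooth replacement is $U$. Theorem \ref{thm_intro} is the closed surface case of the conjecture for this smooth model, in every rank.

Surfaces with punctures or boundary can be studied through the cluster structures of Fock and Goncharov \cite{FG}. Theta bases are constructed in that setting in \cite{GoS,GHKK}, and they are related to curve counts in \cite{AB1,KY,Ma}. Homological mirror symmetry has recently been proved for several such moduli spaces \cite{BHOS,HS}. No cluster structure, and no open torus, is available for $U$. The mirror algebras of \cite{GS1} and \cite{KWY} are defined without a torus, but to our knowledge neither had been determined for a closed surface of genus at least two. Log Calabi--Yau compactifications are constructed by Arg\"uz and Bousseau for $SL(2,\C)$ \cite{AB2}, and by Su in a generality which includes $U$ \cite{Su}. We give a separate construction because we need one adapted to a curve on $S$.

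We do not treat genus two, groups of other types, or quantization. The hypothesis $g\geq3$ is used in the point counts of \S\ref{sec_cut}, in the gluing argument of \S\ref{sec_glue}, and in the estimates of \S\ref{sec_bounded}.

\subsection{Rational curves and Wilson loops}

Let $\eta_U(p_1,\dots,p_s)$ be the number of maps from a general $s$-punctured projective line to $U$ which have contact orders $p_1,\dots,p_s$ at the punctures and send a further marked point to a general point of $U$; see \S\ref{sec_tropical}.

Let $\alpha$ be an oriented non-separating simple closed curve and let $\xi=(\xi_1,\dots,\xi_N)\in\Z^N$ have sum zero. Cut a general twisted local system along $\alpha$, and reglue it by the matrix $\mathrm{diag}(z^{\xi_1},\dots,z^{\xi_N})$ written in an eigenbasis of the monodromy. The contact order of this family at $z=0$ is a point $p(\alpha,\xi)\in U^\trop(\Z)$.

\begin{cor}\label{cor_wilson}
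In $\C[M]$ we have $\langle\var_{p_1}\cdots\var_{p_s}\rangle=\eta_U(p_1,\dots,p_s)$ for all $s\geq 2$, and the counts with $s=2,3$ determine the multiplication. Moreover,
\[
\var_{p(\alpha,\xi)}=\sum_{\xi'}\lambda_1^{\xi'_1}\cdots\lambda_N^{\xi'_N}\,,
\]
where $\lambda_1,\dots,\lambda_N$ are the eigenvalues of the monodromy along $\alpha$ and $\xi'$ runs over the distinct permutations of $\xi$.
\end{cor}

The first assertion is the Frobenius structure conjecture for $U$, in the form proved in \cite{KY} for varieties containing a torus. The second says that twisting along a curve is mirror to a Wilson loop along the same curve.

\subsection{Outline of the paper}

In \S\ref{sec_char}, we cut $S$ along a curve $\alpha$ and describe the locus of $U$ where the eigenvalues along $\alpha$ are fixed. In \S\ref{sec_counts}, we count the rational curves in this locus by cluster methods. In \S\ref{sec_mirror}, we deduce that a subalgebra of the mirror algebra is the algebra of those functions on $M$ which come from $S\setminus\alpha$. A point of the mirror thus defines a local system on $S\setminus\alpha$ for each $\alpha$. In \S\ref{sec_glue}, we glue these local systems and obtain a dominant rational map from a component of the mirror to $M$. In \S\ref{sec_calc}, we show that this map is an isomorphism, by comparing volume forms and using the mapping class group.

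\section{Character varieties of closed surfaces}\label{sec_char}

Throughout, $g\geq3$ and $r=N-1$. We denote by $T\subset G$ the diagonal torus, by $W$ the Weyl group, and by $\Mod(S)$ the mapping class group. A \emph{curve} on $S$ is an isotopy class of oriented non-separating simple closed curves, and $\tau_\alpha$ is the Dehn twist along $\alpha$. A \emph{system} is a collection of disjoint curves with connected complement. For a lattice $\Lambda$, we write $T_\Lambda=\Lambda\otimes\C^*$.

Let $\widehat M=\Hom(\pi_1(S),G)/\!/G$ and $\Gamma=H^1(S,\mu_N)$, so that $M=\widehat M/\Gamma$. The variety $\widehat M$ is irreducible and has symplectic singularities \cite{BS}. A projective representation is \emph{good} if it is irreducible and its centralizer in $PGL(N)$ is trivial. The good locus $M^\circ\subset M$ is smooth, its complement has codimension at least two, and its preimage $\widehat M^\circ\to M^\circ$ is an \'etale $\Gamma$-cover. In particular, $M$ is klt. On each of $U$, $\widehat M^\circ$ and $M^\circ$, we denote by $\sigma$ the Goldman symplectic form and we set $\Omega=\sigma^{d/2}$.

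\subsection{Cutting along a curve}\label{sec_cut}

Let $\alpha$ be the curve with monodromy $A_g$. The surface $S'=S\setminus\alpha$ has genus $g-1$ and two punctures. Set $\Pi=\prod_{i<g}[A_i,B_i]$. For regular $\lambda,\mu\in T$, define
\[
\cA_{\lambda,\mu}=\big\{(A_1,B_1,\dots,A_{g-1},B_{g-1},B)\in G^{2g-1}\ \big|\ \Pi\,\lambda=B\mu B^{-1}\big\}\,.
\]
This affine variety parametrizes $G$-local systems on $S'$ with monodromies $\lambda$ and $\mu^{-1}$ at the punctures, together with an eigenbasis of determinant one at each puncture. The torus $(T\times T)/\mu_N$ acts by rescaling the eigenbases. The fiber over $\lambda$ of the map $\chi_\alpha\colon U\to T/W=\mathbb{A}^r$ given by the characteristic polynomial of $A_g$ is
\[
U_\lambda=\cA_{\lambda,\zeta\lambda}\big/(T/\mu_N)\,,
\]
where $T$ acts diagonally.

We call $(\lambda,\mu)$ \emph{non-resonant} if, for $0<k<N$, no product of $k$ entries of $\lambda$ equals a product of $k$ entries of $\mu$. This holds for $(\lambda,\zeta\lambda)$ when $\lambda$ is general. For a non-resonant pair all the local systems are irreducible, so $\cA_{\lambda,\mu}$ is smooth of pure dimension $d$ and the torus acts freely.

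Fix an ideal triangulation of $S'$ in which both punctures have valency at least three. We recall the coordinates of \cite[\S\S9--10]{FG}. Transporting the eigenbases to the corners of a triangle gives three bases. For $i+j+k=N$ with $i,j,k<N$, take the determinant of the first $i$, $j$ and $k$ vectors of these bases. The determinants attached to an edge by its two adjacent triangles agree up to a sign and a monomial in $\lambda,\mu$, and we keep one of the two. This gives regular functions $a_1,\dots,a_d$ on $\cA_{\lambda,\mu}$.

Let $\cX$ be the moduli stack of framed $PGL(N)$-local systems on $S'$, with cluster coordinates $X_1,\dots,X_d$ and skew-symmetric exchange matrix $\varepsilon$. The rows $\varepsilon_i$ of $\varepsilon$ are non-zero. The natural map $\cA_{\lambda,\mu}\to\cX$ is given by
\begin{equation}\label{eq_X}
X_i=c_i\,a^{\varepsilon_i}\,,
\end{equation}
where $c_i$ is a monomial in $\lambda,\mu$ up to sign.

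Set $\Lambda=\Z^d$, with basis $e_1,\dots,e_d$. The locus where no $a_i$ vanishes is the torus $T_\Lambda$. Indeed, generic triples of decorated flags are freely parametrized by their determinants, and two triples with matching edge determinants glue uniquely. The same holds when one $a_i$ is replaced by its mutation, which is a Laurent monomial in the other coordinates times $(1+X_i)/a_i$. To see this, apply \cite[Lemma 2.12]{BFZ} to a quadrilateral containing the vertex $i$ in its interior. Its space of decorated flags with generic sides is the product of a torus and the open double Bruhat cell. So $\cA_{\lambda,\mu}$ contains $d+1$ open tori.

\begin{lemma}\label{lem_tori}
If $(\lambda,\mu)$ is non-resonant, then $\cA_{\lambda,\mu}$ is irreducible, and the complement of the $d+1$ tori has codimension at least two. The units of $\cA_{\lambda,\mu}$ are constant, and $\bigwedge_i\dlog a_i$ is a nowhere vanishing volume form on it.
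\end{lemma}

\begin{proof}
We spread out and count points over large finite fields $\mathbb{F}_q$, as in \cite{HR}. The Frobenius formula gives
\[
\#\cA_{\lambda,\mu}(\mathbb{F}_q)=|G(\mathbb{F}_q)|^{2g-2}\sum_\chi\frac{\chi(\mu)\chi(\lambda^{-1})}{\chi(1)^{2g-2}}\,,
\]
where $\chi$ runs over the irreducible characters of $G(\mathbb{F}_q)$. By orthogonality and the Cauchy--Schwarz inequality, $\sum_\chi|\chi(\mu)\chi(\lambda^{-1})|\leq (q-1)^r$. Every non-trivial character has degree at least $(q^r-1)/2$ by \cite{LS}. As $2g-2\geq4$, the sum is $1+O(q^{-3})$. Since $|G(\mathbb{F}_q)|=q^{N^2-1}(1+O(q^{-2}))$, the number of points is $q^d+O(q^{d-2})$.

By the Lang--Weil estimates, $\cA_{\lambda,\mu}$ is irreducible. The complement of $T_\Lambda$ has $d\,q^{d-1}+O(q^{d-2})$ points, and so it contains exactly $d$ prime divisors. The $i$-th mutated torus contains a prime divisor along which $a_j$ has order $\delta_{ij}$. These account for all $d$ divisors, and the remaining assertions follow.
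\end{proof}

The same formula shows that every fiber of $\Pi\colon G^{2g-2}\to G$ has $|G(\mathbb{F}_q)|^{2g-3}(1+o(1))$ points, because $\sum_{\chi\neq1}\chi(1)^{-2}=O(q^{-r})$. Hence
\begin{equation}\label{eq_flat}
\Pi\colon G^{2g-2}\to G\ \text{ is flat and surjective, with irreducible fibers.}
\end{equation}

The torus $(T\times T)/\mu_N$ acts freely on $T_\Lambda$ by translations and fixes the $X_i$. Since $\varepsilon$ has corank $2r$, the cocharacter lattice of this torus is $K=\ker\varepsilon\subset\Lambda$. Let $K_0\subset K$ be the cocharacter lattice of the diagonal subtorus $T/\mu_N$. Then $T_{\Lambda/K_0}$ is an open torus in $U_\lambda$.

An element of $K$ is a pair $(\xi,\xi')$ of coweights which are congruent modulo the coroot lattice. We identify coweights with weights in the standard way. After replacing $(X_i,\varepsilon)$ by $(X_i^{-1},-\varepsilon)$ if necessary, we have
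\begin{equation}\label{eq_casimir}
X^{(\xi,\xi')}=\lambda^{\xi}\mu^{-\xi'}\,.
\end{equation}
For a simple coroot at one puncture, this is the formula of \cite[\S9]{FG} for the ratio of two consecutive eigenvalues. In general, the two sides therefore differ by a constant root of unity. To see that it equals $1$, compose a Fuchsian representation of $\pi_1(S)$ with the principal embedding of $PGL(2)$, and frame it by the attracting flag of $\alpha$ on both sides. At this point $\lambda=\mu$ and both sides of \eqref{eq_casimir} are positive.

\subsection{The volume form}

Let $\alpha_1,\dots,\alpha_k$ be a system. We work on $U$ with $k=1$, or on $\widehat M$ with $k\leq3$, and we pass to a finite extension of the function field containing the eigenvalues $\lambda_{j,1},\dots,\lambda_{j,N}$ along $\alpha_j$. Set
\[
\omega_j=\bigwedge_{i=1}^r\dlog(\lambda_{j,i}/\lambda_{j,i+1})\,.
\]
The torus $T^k$ acts by regluing along the curves. This action is Hamiltonian, with the logarithms of the eigenvalues as moment map \cite{Go}, and its reductions are the relative character varieties of the cut surface. Hence
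\begin{equation}\label{eq_volume}
\Omega=c\;\omega_1\wedge\dots\wedge\omega_k\wedge\bigwedge_{i=1}^{kr}\dlog s_i\wedge\Omega'\,,
\end{equation}
where $c\in\C^*$, the $s_i$ are rational eigenfunctions of $T^k$ with independent weights, and $\Omega'$ is the symplectic volume form of the relative character varieties.

The Fock--Goncharov coordinates of the cut surface are defined at the generic point: use Lemma \ref{lem_tori} for $U$, and a Fuchsian point for $\widehat M$. The Goldman form is log-canonical in these coordinates \cite{BK,FG}. So $\Omega'$ may be taken to be a constant times a wedge product of forms $\dlog X^m$. In particular, $\Omega$ is a constant times a wedge product of forms $\dlog f$.

Let $v$ be a divisorial valuation of a function field $F$. The forms $\dlog f$, $f\in F^*$, span a lattice in $\Omega^1_F$ over the valuation ring. For a differential form $\omega$, let $\nu_v(\omega)$ be the smallest valuation of its coefficients in a basis of the corresponding exterior power of this lattice. This number is superadditive under wedge products. It is unchanged if we extend $v$, without rescaling, to a finite extension of $F$, and it does not decrease under an arbitrary extension. If $\omega$ has top degree and $v=\ord_E$, then $\nu_v(\omega)=1+\ord_E(\omega)$.

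We say that a curve is \emph{bounded at $v$} if its eigenvalues are integral, hence units, at an extension of $v$. We say that it is \emph{generic at $v$} if, in addition, their residues generate a field of transcendence degree $r$.

\begin{lemma}\label{lem_half}
Let $v$ be a divisorial valuation, with value group $\Z$, of a finite extension $F$ of $\C(U)$ or of $\C(M)$. Then $\nu_v(\Omega)\geq0$. If $m$ of the curves $\alpha_1,\dots,\alpha_k$ are bounded but not generic at $v$, then $\nu_v(\Omega)\geq m/2$.
\end{lemma}

\begin{proof}
By \eqref{eq_volume}, we have $\nu_v(\Omega)\geq\sum_j\nu_v(\omega_j)$, and each term is non-negative. If $\alpha_j$ is bounded but not generic, then the reduction of $\omega_j$ is zero, so $\nu_v(\omega_j)>0$. The form $\omega_j$ is invariant under scaling of the eigenvalues, and invariant up to sign under their permutations. Thus $\omega_j^{\otimes2}$ is defined over $F$, and $\nu_v(\omega_j)\in\frac12\Z$.
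\end{proof}

\subsection{Divisors and generic representations}

\begin{lemma}\label{lem_top}
\begin{itemize}
\item[(i)] The varieties $U$ and $\widehat M^\circ$ are simply connected, and their Picard groups are torsion.
\item[(ii)] There is no non-zero effective $\Mod(S)$-invariant divisor on $M$.
\item[(iii)] The representation given by the generic point of $M$ is good on every non-abelian subgroup of $\pi_1(S)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By non-abelian Hodge theory, $U$ and the irreducible locus of $\widehat M$ are homeomorphic to moduli spaces of stable Higgs bundles. For $g\geq3$, these contain the cotangent bundle of the moduli space of stable bundles with fixed determinant, with complement of codimension at least two \cite[Theorem II.6]{Fa}. That moduli space is simply connected and has $b_2=1$ \cite{AtB,DU}. So the same holds for $U$ and $\widehat M^\circ$.

By Lemma \ref{lem_half}, $\Omega$ is a non-zero logarithmic form, so its cohomology class is non-zero on every dense Zariski open subset. The same is then true of $\sigma$. Hence $H^2(-,\C)$ injects into the cohomology of every such subset, and all rational first Chern classes vanish. Since $b_1=0$, the Picard group is torsion.

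(ii) By (i), a multiple of the preimage of such a divisor is the divisor of some $f\in\C[\widehat M]$, and the units of $\C[\widehat M]$ are constant. The group $\Mod(S)$ is perfect, so $f$ is invariant. It acts ergodically on the $SU(N)$ character variety \cite{PX}, which is Zariski dense in $\widehat M$. Thus $f$ is constant.

(iii) We may assume that the subgroup is finitely generated, and then goodness is an open condition. It holds at a Fuchsian point, where the subgroup is Zariski dense in the principal $PGL(2)$.
\end{proof}

\subsection{Tropical character varieties}\label{sec_tropical}

Let $V$ be a smooth irreducible affine variety with a nowhere vanishing volume form having at most simple poles along all divisorial valuations. The set $V^\trop(\Z)$ consists of $0$ and of the valuations $m\ord_E$, where $m\geq1$ and the form has a pole along $E$. If $V$ is birational to $T_\Lambda$ with an invariant volume form, these are the monomial valuations, and $V^\trop(\Z)=\Lambda$.

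For $s\geq2$, fix general points $x_1,\dots,x_s\in\C$ and $u\in V$. We denote by $\eta_V(p_1,\dots,p_s)$ the number of maps
\[
\gamma\colon\PP^1\setminus\{x_1,\dots,x_s\}\to V\,,\qquad \gamma(\infty)=u\,,
\]
with contact order $p_j$ at $x_j$. For $p_j=m\ord_E$, this means that $\gamma$ meets the open stratum of $E$ at $x_j$ with multiplicity $m$, on a normal crossings compactification containing $E$. For $p_j=0$, it means that $\gamma$ extends over $x_j$ inside $V$. This is \cite[Definition 1.1]{KY}, summed over curve classes.

The logarithmic tangent bundle pulls back to a trivial bundle along such a map; see \cite[\S3]{KY}. Therefore the counted maps are reduced points of their moduli space, they avoid any given subset of codimension two, and they meet any given reduced divisor of $V$ transversely.

Let $U^\trop_\alpha\subset U^\trop(\Z)$ be the set of points at which $\alpha$ is bounded.

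\begin{lemma}\label{lem_trop}
We have $U^\trop_\alpha=(\Lambda/K_0)/W$, where $W$ acts on $U_\lambda^\trop(\Z)=\Lambda/K_0$ by reordering the eigenvalues. The group $\Mod(S)$ acts on $U^\trop(\Z)$ and preserves the numbers $\eta_U$.
\end{lemma}

\begin{proof}
Ordering the eigenvalues along $\alpha$ gives a Galois extension of $\C(U)$ with group $W$. It is the function field of $T\times T_{\Lambda/K_0}$. We may take the $s_i$ in \eqref{eq_volume} to be monomials, so $\Omega$ pulls back to an invariant volume form on this torus. Thus every point of $U^\trop(\Z)$ is the restriction of a monomial valuation with rational weights. The curve $\alpha$ is bounded exactly when the weights vanish on the first factor. Such a valuation is trivial on $\C(T)$, on which $W$ acts faithfully, so it is unramified over $\C(U)$. This proves the first assertion.

The mapping class group of $S$ with one marked point acts on $U$ and preserves $\Omega$. The kernel of its map to $\Mod(S)$ fixes projective local systems, so it acts through $\Gamma$. The group $\Gamma$ is generated by regluings along curves by central elements. Each of these is a translation of the corresponding torus, and so acts trivially on $U^\trop(\Z)$.
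\end{proof}

\section{Rational curves and cluster theta functions}\label{sec_counts}

After recalling the theta functions on $\cX$ in \S\ref{sec_theta}, we use them in \S\ref{sec_calc_counts} to count rational curves in $\cA_{\lambda,\mu}$. In \S\ref{sec_match}, we restrict them to the local systems which extend to $S$.

We will use the following remark several times. Suppose that two commutative algebras carry linear forms $\langle-\rangle$, and that the pairing $\langle ff'\rangle$ of the second is non-degenerate.
\begin{equation}\label{eq_principle}
\text{A linear bijection which preserves }\langle ff'\rangle\text{ and }\langle ff'f''\rangle\text{ is multiplicative.}
\end{equation}

\subsection{Theta functions on the twice-punctured surface}\label{sec_theta}

Let $\theta_m$, $m\in\Lambda$, be the theta functions of \cite{GHKK} for the cluster Poisson variety with exchange matrix $\varepsilon$. The surface $S'$ satisfies the hypotheses of \cite[Theorems 1.2--1.4]{GoS}. By \cite[Theorem 1.1]{Sh}, the regular functions on the cluster variety are the regular functions on $\cX$. These results give the following properties.
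\begin{itemize}
\item[(T1)] The $\theta_m$ form a basis of $\C[\cX]$. Each is a Laurent polynomial of the form $X^m(1+\sum_{n}b_nX^n)$, where $n\in\Z_{\geq0}^d\setminus\{0\}$ and $b_n\in\Z_{\geq0}$. The same holds in every seed. Under mutation at $i$, the index changes by
\[
m_i\longmapsto-m_i+\min\Big(\sum_j\max(\varepsilon_{ij},0)\,m_j\,,\ \sum_j\max(-\varepsilon_{ij},0)\,m_j\Big)\,.
\]
\item[(T2)] The mapping class group of $S'$ and the group $W\times W$ act on $\cX$ by cluster transformations. They permute the theta functions according to the rule in (T1).
\item[(T3)] For $k\in K$, we have $\theta_k=X^k$ and $\theta_{m+k}=X^k\theta_m$. The monomial $X^k$ occurs in $\theta_m$ only if $m=k$.
\end{itemize}
Property (T3) holds because the bending of a broken line depends only on its exponent modulo $K$, and no bend begins or ends with an exponent in $K$.

For $f\in\C[\cX]$, let $\langle f\rangle$ be the coefficient of $\theta_0$. By (T3), it is the constant term of the Laurent polynomial $f$. The associated pairing is non-degenerate: if $m$ is an exponent of $f$ which is minimal for the coordinatewise order, then $\langle f\theta_{-m}\rangle\neq0$.

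\subsection{Calculation of the curve counts}\label{sec_calc_counts}

For very general coefficients, the next lemma is a theorem of Mandel. We need it for the special pairs $(\lambda,\zeta\lambda)$. The specialization argument uses the decomposition of a tropical curve into a spine and twigs, as in \cite{KY}.

\begin{lemma}\label{lem_counts}
For every non-resonant pair $(\lambda,\mu)$ and all $m_1,\dots,m_s\in\Lambda$, we have
\[
\eta_{\cA_{\lambda,\mu}}(m_1,\dots,m_s)=\langle\theta_{m_1}\cdots\theta_{m_s}\rangle\,.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: very general pairs.} Take a toric compactification of $T_\Lambda$ in which the divisors with rays $e_i$ are disjoint, and blow up the hypersurface $1+c_ia^{\varepsilon_i}=0$ in the $i$-th of them. By Lemma \ref{lem_tori} and \cite[\S3]{GHK}, the interior of this pair agrees with $\cA_{\lambda,\mu}$ in codimension one. It contains no complete curve, because the $e_i$ are linearly independent and so the boundary spans the Picard group.

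Up to rescaling the $a_i$, the coefficients $c_i$ are determined by the values of the $X^k$, $k\in K$. By \eqref{eq_casimir}, they are very general when $(\lambda,\mu)$ is. The pair is then an interior-curve free cluster log pair in the sense of \cite{Ma}. For such a pair, \cite[Theorem 1.1]{Ma} identifies the naive counts with the $\theta_0$-coefficients of products of theta functions. It remains to show that the count at a non-resonant pair $(\lambda_0,\mu_0)$ equals the generic count.

\smallskip\noindent
\emph{Step 2: equations.} Write $m_j=(m_{j,1},\dots,m_{j,d})$. A counted map has the form
\[
a_i(z)=u_i\,Q_i(z)\prod_{j=1}^s(z-x_j)^{m_{j,i}}\,,
\]
where $Q_i$ is monic of degree $-\sum_jm_{j,i}$. The roots of $\prod_iQ_i$ are simple and different from the $x_j$, and $1+c_ia^{\varepsilon_i}$ vanishes at each root of $Q_i$. There are as many equations as roots, and the counted maps are non-degenerate solutions. So each counted map for $(\lambda_0,\mu_0)$ deforms uniquely with $(\lambda,\mu)$. We must show that every counted map for the generic pair specializes to one for $(\lambda_0,\mu_0)$.

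Let $F$ be an algebraic closure of $\C(\lambda,\mu,u)$. Choose $b\in\R^d$ with $\Q$-linearly independent coordinates, and order $\R^2$ lexicographically. Let $\val\colon F^*\to\R^2$ extend the monomial valuation which gives weight $(1,0)$ to local parameters at $(\lambda_0,\mu_0)$ and weight $(0,b_i)$ to $u_i$. Then $\val(c_i)=0$.

Fix a counted map over $F$, and consider the tree of discs spanned by $\infty$, the $x_j$ and the roots of the $Q_i$. The Gauss valuations of the $a_i$ define a balanced piecewise affine map from this tree to $\Lambda\otimes\R^2$. The \emph{spine} is the subtree spanned by $\infty$ and the $x_j$. It is a star centered at the unit disc. The other branches are \emph{twigs}. Below, a \emph{functional} is a non-zero element of $\Hom(\Lambda,\Q)$.

\smallskip\noindent
\emph{Step 3: each edge of a twig maps into the kernel of a functional.} On the leg ending at a root of $Q_i$, the function $a^{\varepsilon_i}$ has constant valuation because $\varepsilon_{ii}=0$. Its value at the root is $-c_i^{-1}$, so this leg maps into $\ker\varepsilon_i$. We proceed inductively towards the spine. If the functionals of the outer edges at a vertex are proportional, then by balancing they also vanish on the inner edge. Otherwise a two-dimensional space of functionals vanishes at the vertex, and one of them vanishes on the direction of the inner edge.

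\smallskip\noindent
\emph{Step 4: the spine.} Near $\infty$, the tree maps to the point $(0,b)$, at which no functional vanishes. By Step 3, no twig is attached between $\infty$ and the center of the star, the center included.

Now follow the branch towards $x_j$. We claim that each edge starts at a point $(0,b')$ and has a direction $m'\in\Lambda$ such that no functional vanishes on both $b'$ and $m'$. This is true for the first edge. Suppose that it is true for some edge, and that this edge ends at a point $b''$ where twigs are attached. Some functional $\ell$ vanishes at $b''$. Every such functional satisfies $\ell(m')\neq0$, since otherwise $\ell(b')=0$ as well. It follows that $\ell$ is unique up to a scalar, and that the length of the edge lies in $0\times\R$. By uniqueness, $\ell$ vanishes on the directions of all the twigs attached at $b''$. So the next direction $m''$ satisfies $\ell(m'')=\ell(m')\neq0$, which proves the claim.

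\smallskip\noindent
\emph{Step 5: specialization.} By Step 4, $\val(z_0-x_j)\in0\times\R$ for every root $z_0$ and every $j$. We reduce with respect to the first component of $\val$. Each $Q_i$ reduces to a monic polynomial which does not vanish at any $x_j$, and $u$ reduces to the generic point of $\cA_{\lambda_0,\mu_0}$.

The matrix entries on $\cA_{\lambda,\mu}$ are Laurent polynomials in the $a_i$ whose coefficients are regular at $(\lambda_0,\mu_0)$. Along our map they have non-negative Gauss valuation and poles only at the $x_j$. Their reductions therefore have poles only at the $x_j$. So the reduction is a map to $\cA_{\lambda_0,\mu_0}$ through the generic point, with contact orders $m_1,\dots,m_s$, as required.
\end{proof}

Reordering the eigenbases by $(w,w')\in W\times W$, with a correction of signs, gives an isomorphism $\cA_{\lambda,\mu}\simeq\cA_{w\lambda,w'\mu}$. A mapping class of $S$ with a marked point which is supported away from $\alpha$ gives an automorphism of $\cA_{\lambda,\zeta\lambda}$. By Lemma \ref{lem_tori}, these maps preserve the volume forms up to constants. So they act on $\Lambda$, viewed as a set of valuations.

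\begin{lemma}\label{lem_equiv}
These actions on $\Lambda$ agree with the actions in \textup{(T2)}.
\end{lemma}

\begin{proof}
Let $f$ be one of these permutations of $\Lambda$, and let $f'$ be the corresponding permutation in (T2). By Lemma \ref{lem_counts} and \eqref{eq_principle}, $\theta_m\mapsto\theta_{f(m)}$ is an algebra automorphism. So $\delta\colon\theta_m\mapsto\theta_{f'^{-1}f(m)}$ is one as well.

The maps $f$ and $f'$ agree on $K$, by \eqref{eq_casimir}. The values of the valuation $m$ on the $X_i$ form the vector $\varepsilon m$. Since the $X$-coordinates of every seed are non-constant on $\cA_{\lambda,\mu}$, these values change under mutation by the tropicalized mutation rule. Hence $f$ and $f'$ induce the same map on $\varepsilon\Lambda=\Lambda/K$. Therefore $\delta$ is $\C[K]$-linear and $\delta(\theta_m)=X^{\kappa(m)}\theta_m$ for a function $\kappa\colon\Lambda\to K$.

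The theta functions give a basis of eigenvectors of $\delta$ in the free $\C[K]$-module $\C[\cX]$. By (T1), $\theta_{m+m'}$ occurs in $\theta_m\theta_{m'}$. Thus $\kappa$ is additive. The same argument shows that $\kappa$ is additive in the coordinates of the seed mutated at $i$. The change of coordinates in (T1) is not linear, because $\varepsilon_i\neq0$. So $\kappa$ does not depend on the $i$-th coordinate. This holds for all $i$, and so $\kappa=0$.
\end{proof}

\subsection{Matching the eigenvalues}\label{sec_match}

Set $\cC=\C[M]$. Let $\cC_\alpha\subset\cC$ be the subalgebra of functions pulled back from the $PGL(N)$ character variety of $S\setminus\alpha$. Define
\[
\widetilde\cC_\alpha=\C[\cX]\big/(X^k-1\mid k\in K_0)\,.
\]
By (T3), this algebra has a basis $\overline\theta_m$ indexed by $m\in\Lambda/K_0$, which is permuted by the diagonal subgroup $W\subset W\times W$. The coefficient $\langle f\rangle$ of $\overline\theta_0$ is the constant term of the image of $f$ in $\C[\Lambda/K_0]$.

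\begin{lemma}\label{lem_match}
The map $\widetilde\cC_\alpha\to\C[\Lambda/K_0]$ is injective, and $\widetilde\cC_\alpha^W=\cC_\alpha$. The pairing $\langle ff'\rangle$ is non-degenerate on $\widetilde\cC_\alpha$ and on $\cC_\alpha$.
\end{lemma}

\begin{proof}
We have $\Hom(\pi_1(S'),G)=G^{2g-1}$. The map $(A_g,\Pi A_g)$ from this space to $G\times G$ is flat by \eqref{eq_flat}. The regular functions on the Grothendieck--Springer space of $G$ are those on $G\times_{T/W}T$. By flat base change,
\[
\C[\cX]=\C\big[G^{2g-1}\times_{(T/W)^2}T^2\big]^{G\times\Gamma'}\,,\qquad\Gamma'=H^1(S',\mu_N)\,.
\]
By \eqref{eq_casimir}, the equations $X^k=1$, $k\in K_0$, cut out the diagonal of $T^2$. Hence $\widetilde\cC_\alpha=\C[\cY]^{G\times\Gamma'}$, where $\cY=G^{2g-1}\times_{(T/W)^2}T$.

By \eqref{eq_flat}, the scheme $\cY$ is flat with irreducible fibers over the integral scheme $G\times_{T/W}T\times_{T/W}G$. Its generic fiber is a base change of the generic fiber of $\Pi$, and so it is reduced. Thus $\cY$ is integral. The torus chart meets $\cY$ at a Fuchsian point, which gives the injectivity. The quotient $\cY/W$ is the closure in $G^{2g-1}$ of the set of representations which extend to $\pi_1(S)$. This gives $\widetilde\cC_\alpha^W=\cC_\alpha$.

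Let $f\in\widetilde\cC_\alpha$ be non-zero, and let $m$ be one of its exponents. By the positivity in (T1), $-m$ is an exponent of $\overline\theta_{-m}$. So the Newton polytope of $f\overline\theta_{-m}$ contains the origin. By the theorem of Duistermaat and van der Kallen \cite{DvdK}, some positive power of $f\overline\theta_{-m}$ has a non-zero constant term. This proves non-degeneracy on $\widetilde\cC_\alpha$. Averaging over $W$ gives it on $\cC_\alpha$.
\end{proof}

\section{The intrinsic mirror algebra}\label{sec_mirror}

We recall the intrinsic mirror algebra in \S\ref{sec_def} and construct a compactification adapted to $\alpha$ in \S\ref{sec_compact}. In \S\ref{sec_sub}, we identify $\cC_\alpha$ with a subalgebra of the mirror algebra.

\subsection{Definition of the intrinsic mirror algebra}\label{sec_def}

Let $(Y,D)$ be a smooth projective compactification of $U$ with simple normal crossings boundary. A component of $D$ is \emph{essential} if $\Omega$ has a pole along it. A stratum is essential if all the components containing it are. Let $\Delta$ be the dual complex of the essential strata. The integral points of the cone over $\Delta$ are the elements of $U^\trop(\Z)$.

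\begin{defn}\label{def_adm}
The compactification $(Y,D)$ is \emph{admissible} if $D$ is the support of an effective ample divisor, intersections of components of $D$ are connected, and \cite[Assumptions 1.1]{GS2} hold. These assumptions are:
\begin{itemize}
\item[(i)] there is an essential stratum of dimension zero;
\item[(ii)] the essential strata of dimension one meet only essential components;
\item[(iii)] the essential boundary of each essential stratum of dimension at least two is connected.
\end{itemize}
\end{defn}

The product in $R_{(Y,D)}$ is $\var_p\var_{p'}=\sum_{p'',\beta}N^\beta_{pp'p''}t^\beta\var_{p''}$, where $\beta$ is an effective curve class and $N^\beta_{pp'p''}$ is a punctured Gromov--Witten invariant. It is commutative and associative, with unit $\var_0$ \cite{GS1}. We use only the following three properties. For a divisor $E$ supported on $D$, we write $p(E)$ for the value of the valuation $p$ on $E$.
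\begin{itemize}
\item[(M1)] If $N^\beta_{pp'p''}\neq0$, then $\beta\cdot E=p(E)+p'(E)-p''(E)$ for every such $E$ \cite[\S1]{GS1}. Taking $E$ effective and ample with support $D$ shows that the sums are finite.
\item[(M2)] The terms with $\beta=0$ give the Stanley--Reisner ring of $\Delta$ \cite[\S1]{GS1}.
\item[(M3)] At $t=1$, we have $\langle\var_{p_1}\cdots\var_{p_s}\rangle=\eta_U(p_1,\dots,p_s)$. This is due to Johnston \cite[Theorems 1.1 and 1.5]{J}.
\end{itemize}

\subsection{A compactification adapted to a curve}\label{sec_compact}

\begin{lemma}\label{lem_compact}
There is an admissible compactification $(Y,D)$ such that $\chi_\alpha$ extends to a morphism $Y\to\PP^r$, and such that $\Delta$ and all of its links have the rational homology of spheres of their dimensions.
\end{lemma}

\begin{proof}
Choose a normal crossings compactification $(Y_0,D_0)$ to which $\chi_\alpha$ extends, with $D_0$ the support of an effective ample divisor $L_0$. By Lemma \ref{lem_half}, $K_{Y_0}+D_0\sim E_0:=\mathrm{div}(\Omega)+D_0$ is effective and supported on $D_0$. Replacing a small multiple of $L_0$ in $D_0$ by a general equivalent divisor gives a klt pair with big boundary. So, by \cite{BCHM}, the $(K_{Y_0}+D_0)$-minimal model program over $\PP^r$ with scaling of $L_0$ terminates.

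It ends with a $\Q$-factorial dlt pair $(Y_1,D_1)$ on which the transform $E_1$ of $E_0$ is semiample over $\PP^r$. Only curves in the boundary are contracted, so $U$ is open in $Y_1$. As $U$ is affine, its complement is $D_1$. For every divisorial valuation $v$, the number $\nu_v(\Omega)$ is the log discrepancy of $(Y_1,D_1)$ plus $v(E_1)$. Hence $v(E_1)=0$ for all $v\in U^\trop(\Z)$.

We claim that $E_1=0$. A section of a multiple of $E_1$ on the geometric generic fiber is a Laurent polynomial on $T_{\Lambda/K_0}$ which is non-negative at every monomial valuation, and so it is constant. Therefore $E_1$ is the pullback of an effective relatively ample $\Q$-divisor $E_2$ on a birational model of $\PP^r$.

The divisor $E_2$ contains no strict transform of a divisor of $\mathbb{A}^r$, because $\chi_\alpha\colon U\to\mathbb{A}^r$ is surjective by \eqref{eq_flat}. Nor does it contain the strict transform of the hyperplane at infinity. Indeed, consider a monomial valuation of $T\times T_{\Lambda/K_0}$ with weights $(-1,0,\dots,0,1)$ on the eigenvalues. The $r$ elementary symmetric functions have valuation $-1$, and their ratios have algebraically independent residues. So its center on $\PP^r$ is that hyperplane. Thus $E_2$ is exceptional, and it vanishes by the negativity lemma. This proves the claim, and so $K_{Y_1}+D_1\sim0$.

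Let $H$ denote the pullback of the hyperplane at infinity. Because of the scaling, the transform $L_1$ of $L_0$ is nef over $\PP^r$. By the bound on the lengths of extremal rays, $L_1+nH$ is nef for large $n$. It is effective, with support $D_1$.

Let $(Y,D)$ be obtained from a log resolution of $(Y_1,D_1)$ which is an isomorphism over the normal crossings locus, by blowing up strata until intersections are connected. By Lemma \ref{lem_top}(i), some ample divisor on $Y$ is supported on $D$. Adding a small multiple of it to the pullback of $L_1+nH$ gives an effective ample $\Q$-divisor with support $D$.

A monomial valuation of rational rank $d$ on $T\times T_{\Lambda/K_0}$ has log discrepancy zero, so its center on $Y_1$ is a stratum of dimension zero. The conditions of Definition \ref{def_adm} now follow from \cite[\S1.2]{GS2}; they are preserved by blowing up strata. Finally, $\Delta$ is a subdivision of the dual complex of $D_1$. The dual complex of a projective dlt pair with $K+D\sim0$ and a stratum of dimension zero has the rational homology of a sphere \cite[Proposition 31 and Paragraph 32]{KX}. By adjunction, this also applies to the links.
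\end{proof}

From now on, we fix this compactification and set $R=R_{(Y,D)}|_{t=1}$. Let $L$ be an effective ample divisor with support $D$. For every curve $\gamma$, let $R_\gamma\subset R$ be the span of the $\var_p$ with $p\in U^\trop_\gamma$.

\begin{lemma}\label{lem_rees}
\begin{itemize}
\item[(i)] The span $\widetilde R\subset R[z]$ of the elements $z^n\var_p$ with $n\geq p(L)$ is a finitely generated, reduced, graded Gorenstein algebra of dimension $d+1$. Its canonical module is generated in degree one.
\item[(ii)] The subspace $R_\alpha$ is a subalgebra, and it is integrally closed in $R$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We use the degeneration to the Stanley--Reisner ring, as in \cite{KWY,KY}. By (M1) and (M2), $\widetilde R$ is a subalgebra and $\widetilde R/(z)$ is the Stanley--Reisner ring of $\Delta$, with positive weights on the vertices. This ring is reduced. By Lemma \ref{lem_compact}, it is Gorenstein with canonical module generated in degree zero \cite[\S5.6]{BH}. The assertion follows because $z$ is a non-zero-divisor of degree one.

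(ii) The divisor $H$ is nef, and $p\in U^\trop_\alpha$ if and only if $p(H)=0$. Give $\var_p$ the degree $(p(H),p(L))$, ordered lexicographically. By (M1) and (M2), this defines a filtration of the algebra $R$ whose associated graded ring is the Stanley--Reisner ring. So $R_\alpha$ is a subalgebra. Since the graded ring is reduced, $\deg f^n=n\deg f$. An element outside $R_\alpha$ therefore satisfies no monic equation over $R_\alpha$.
\end{proof}

\subsection{The subalgebra attached to a curve}\label{sec_sub}

The group $\Mod(S)$ acts linearly on $R$ by permuting the theta functions. It does not act on $Y$, so we do not yet know that it preserves the product. Let $J\subset R$ be the kernel of the pairing $\langle ff'\rangle$, which is an ideal. By (M3) and Lemma \ref{lem_trop}, $\Mod(S)$ preserves $J$. By \eqref{eq_principle}, it acts on $R/J$ by algebra automorphisms.

\begin{prop}\label{prop_iota}
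There are linear bijections $\iota_\gamma\colon\cC_\gamma\to R_\gamma$, one for each curve $\gamma$, such that $\varphi\circ\iota_\gamma=\iota_{\varphi(\gamma)}\circ\varphi$ for all $\varphi\in\Mod(S)$. The map $\iota_\alpha$ is an algebra isomorphism. Each $\iota_\gamma$ induces an injective algebra homomorphism $\cC_\gamma\to R/J$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem_trop} and \ref{lem_equiv}, a point $p\in U_\alpha^\trop$ is a $W$-orbit in $\Lambda/K_0$ for the action (T2). By Lemma \ref{lem_match}, the sums $\Theta_p=\sum_{m\in p}\overline\theta_m$ form a basis of $\cC_\alpha$. Define $\iota_\alpha(\Theta_p)=\var_p$.

Let $p_1,\dots,p_s\in U_\alpha^\trop$. Along a map counted by $\eta_U(p_1,\dots,p_s)$, the function $\chi_\alpha$ has no pole, and so it is constant. The map therefore lies in a general fiber $U_\lambda$, and
\[
\eta_U(p_1,\dots,p_s)=\sum_{m_1\in p_1,\dots,m_s\in p_s}\eta_{U_\lambda}(m_1,\dots,m_s)\,.
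\]
The torsor $\cA_{\lambda,\zeta\lambda}\to U_\lambda$ is trivial over a punctured line. The lifts of a map with a given value at $\infty$ form a torsor under $\{(k_j)\in K_0^s\mid\sum_jk_j=0\}$, and $(k_j)$ adds $k_j$ to the $j$-th contact order. Choose lifts $\widetilde m_j\in\Lambda$ of the $m_j$. By Lemma \ref{lem_counts} and (T3),
\[
\eta_{U_\lambda}(m_1,\dots,m_s)=\sum_{k\in K_0}\eta_{\cA_{\lambda,\zeta\lambda}}(\widetilde m_1+k,\widetilde m_2,\dots,\widetilde m_s)=\langle\overline\theta_{m_1}\cdots\overline\theta_{m_s}\rangle\,.
\]
With (M3), this gives $\langle\var_{p_1}\cdots\var_{p_s}\rangle=\langle\Theta_{p_1}\cdots\Theta_{p_s}\rangle$. By Lemma \ref{lem_match}, Lemma \ref{lem_rees}(ii) and \eqref{eq_principle}, the map $\iota_\alpha$ is an algebra isomorphism and $R_\alpha\cap J=0$.

By Lemma \ref{lem_equiv}, $\iota_\alpha$ commutes with the stabilizer of $\alpha$. Since $\Mod(S)$ acts transitively on curves, we may define $\iota_{\varphi(\alpha)}=\varphi\circ\iota_\alpha\circ\varphi^{-1}$.
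\end{proof}

\begin{lemma}\label{lem_handle}
Let $\beta$ and $\gamma$ be curves meeting transversely at one point. If $f\in\cC$ is pulled back from $S\setminus(\beta\cup\gamma)$, then $\iota_\beta(f)=\iota_\gamma(f)$.
\end{lemma}

\begin{proof}
Some edge $e$ of the triangulation of $S'$ joins the two punctures. By equivariance, we may assume that $\beta=\alpha$ and $\gamma\cap S'=e$. We may also choose the generators so that $B$ is the transport along $e$, which is the monodromy along $\gamma$ up to inversion. One of the coordinates on $e$ is then $a_i=B_{N1}$, up to a constant.

Lift $f$ to a function $\widetilde f\in\C[\cX]$ pulled back from $S'\setminus e$. The coordinates on $e$ parametrize the regluing along $e$, so the Laurent polynomial $\widetilde f$ does not involve $X_i$. Let $\Xi\subset\Lambda$ be the set of indices which occur in the theta expansion of $\widetilde f$. By (T1), the minimal elements of $\Xi$ for the coordinatewise order are exponents of $\widetilde f$. Hence every $m\in\Xi$ has non-negative $i$-th coordinate. In other words, the valuation $m$ is non-negative on $B_{N1}$.

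The function $\widetilde f$ is $W\times W$-invariant, and so is $\Xi$. By Lemma \ref{lem_equiv}, every $m\in\Xi$ is non-negative on all the entries of $B$. So $\gamma$ is bounded at every point which occurs in $\iota_\alpha(f)$, that is, $\iota_\alpha(f)\in R_\alpha\cap R_\gamma$.

The twist $\tau_\gamma$ acts trivially on $\cC_\gamma$, hence on $R_\gamma$, and likewise for $\alpha$. Thus $\tau_\alpha$ and $\tau_\gamma$ fix both $f$ and $\iota_\alpha(f)$. The group that they generate contains an element $\varphi$ with $\varphi(\alpha)=\gamma$. Then $\iota_\gamma(f)=\iota_\gamma(\varphi f)=\varphi\,\iota_\alpha(f)=\iota_\alpha(f)$.
\end{proof}

\section{Gluing local systems}\label{sec_glue}

In this section, we assemble the maps $\iota_\gamma$ into a single homomorphism defined on $\cC$. The idea of recovering a character from its restrictions to subsurfaces appears, for $SL(2)$, in the work of Luo \cite{Luo}.

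Since $\cC_\alpha\to R/J$ is injective, some irreducible component $Z$ of $\Spec R/J$ dominates $\Spec\cC_\alpha$. Let $F$ be its function field. For every curve $\gamma$, the homomorphism $\iota_\gamma\colon\cC_\gamma\to F$ defines, up to conjugation, a semisimple representation
\[
\rho_\gamma\colon\pi_1(S\setminus\gamma)\to PGL(N,\overline F)\,.
\]
We call $\gamma$ \emph{dominant} if $\cC_\gamma\to F$ is injective. In that case, after an extension of scalars, $\rho_\gamma$ is the restriction of the generic point of $M$. By Lemma \ref{lem_top}(iii), it is then good on every non-abelian subgroup.

\subsection{Two disjoint curves}

\begin{lemma}\label{lem_overlap}
Let $(\beta,\gamma)$ be a system with $\beta$ dominant. Then $\rho_\beta$ and $\rho_\gamma$ are conjugate on $\pi_1(S\setminus(\beta\cup\gamma))$.
\end{lemma}

\begin{proof}
The surface $S\setminus(\beta\cup\gamma)$ is the union of a disc with four holes and a surface $\Sigma$ of genus $g-2\geq1$ with one boundary circle. Take the base point on that circle. Let $y,w_0,w_1,y'$ be standard generators for the disc, where $y,y'$ surround the two sides of $\beta$ and $w_0,w_1$ surround the two sides of $\gamma$.

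Let $\delta$ be a curve which is disjoint from $\Sigma$ and meets each of $\beta,\gamma$ once. By Lemma \ref{lem_handle}, $\iota_\beta=\iota_\delta=\iota_\gamma$ on functions pulled back from the connected surface $\Sigma_\delta=S\setminus(\beta\cup\gamma\cup\delta)$. As $\rho_\beta$ is irreducible on $\Sigma_\delta$, the two representations are conjugate there.

Conjugate them so that they are equal on $\pi_1(\Sigma)$, and let $E$ be the subgroup on which they are equal. Since $\rho_\beta$ is good on $\pi_1(\Sigma)$, the group $E$ contains $\pi_1(\Sigma_\delta)$ for every $\delta$ as above. Moreover,
\begin{equation}\label{eq_normal}
\text{an element which normalizes a non-abelian subgroup of }E\text{ belongs to }E.
\end{equation}
Indeed, for such an element $x$, the matrix $\rho_\gamma(x)^{-1}\rho_\beta(x)$ centralizes the image of that subgroup.

Set $c=w_0w_1$, and define $w_k$ for all $k\in\Z$ by $w_kw_{k+1}=c$. The $w_k$ are the images of $w_0$ under the powers of the half twist exchanging the two sides of $\gamma$. Thus $yw_k$ is a simple loop surrounding one side of $\beta$ and one side of $\gamma$. Join these two holes by an arc inside the loop, and the other two holes by an arc outside it. The two arcs form a curve $\delta$ with $yw_k\in\pi_1(\Sigma_\delta)$. So $yw_k\in E$ for all $k$.

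Hence $E$ contains the non-abelian group generated by the elements $w_k^{-1}w_l$. This group is normalized by $c$, because $w_{k+2}=c^{-1}w_kc$. By \eqref{eq_normal}, $c\in E$. Since $w_k^{-1}w_{k+1}=w_k^{-2}c$, we also have $w_k^2\in E$. The elements $w_0^2,w_0w_1,w_1^2$ generate a subgroup of index two in $\langle w_0,w_1\rangle$. Applying \eqref{eq_normal} again gives $w_0,w_1\in E$, and so $y\in E$. Finally, $y'\in E$ because $yw_0w_1y'\in\pi_1(\Sigma)$.
\end{proof}

\subsection{The rational map to the dual character variety}

\begin{prop}\label{prop_j}
There is a unique homomorphism $j\colon\cC\to F$ which restricts to $\iota_\gamma$ on every $\cC_\gamma$. It is injective. The variety $Z$ is an irreducible component of $\Spec R$, and $F$ is a finite extension of $\C(M)$.
\end{prop}

\begin{proof}
Let $(\beta,\gamma)$ be a system with $\beta$ dominant. The open sets $S\setminus\beta$ and $S\setminus\gamma$ cover $S$ and have connected intersection. By Lemma \ref{lem_overlap} and van Kampen's theorem, $\rho_\beta$ and $\rho_\gamma$ glue to a representation of $\pi_1(S)$. It is unique up to conjugation, because $\rho_\beta$ is good on the intersection.

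This representation lifts to $SL(N)$. Indeed, a lift of $\rho_\beta$ has the same spectrum on the two sides of $\beta$, and this spectrum is generic, so it is not preserved by any non-trivial scalar. We obtain a point of $M(\overline F)$, which is Galois invariant by uniqueness. It defines a homomorphism $j_{\beta\gamma}\colon\cC\to F$, the only one extending both $\iota_\beta$ and $\iota_\gamma$.

Some power $\tau_\beta^n$, $n\geq1$, preserves $Z$. It commutes with $\iota_\beta$ and $\iota_\gamma$, hence with $j_{\beta\gamma}$. So the kernel of $j_{\beta\gamma}$ defines a $\tau_\beta^n$-invariant subvariety of $M$ which dominates $\Spec\cC_\beta$. A very general fiber of $M\to\Spec\cC_\beta$ is an orbit of the torus of regluings along $\beta$. The twist $\tau_\beta^n$ acts on it by translation by the $n$-th power of the monodromy, which generates a Zariski dense subgroup. The subvariety is therefore all of $M$, and $j_{\beta\gamma}$ is injective. In particular, $\gamma$ is dominant.

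The complex of systems of a surface of genus $g$ is $(g-2)$-connected \cite{Ha}. As $g\geq3$, this complex and the links of its vertices are connected. It follows first that all curves are dominant. It also follows that $j_{\beta\gamma}$ is independent of the system, provided that $j_{\beta\gamma}=j_{\beta\delta}$ for every system $(\beta,\gamma,\delta)$.

To check this, note that by Lemma \ref{lem_overlap} the representation given by $j_{\beta\gamma}$ is conjugate to $\rho_\delta$ on $S\setminus(\beta\cup\delta)$ and on $S\setminus(\gamma\cup\delta)$. These sets cover $S\setminus\delta$, and $\rho_\delta$ is good on their connected intersection. So $j_{\beta\gamma}$ extends $\iota_\delta$, as required.

Finally, $\dim Z\geq d$ because $j$ is injective, while $\dim\Spec R=d$ by Lemma \ref{lem_rees}(i).
\end{proof}

\section{Calculation of the intrinsic mirror algebra}\label{sec_calc}

We now have a dominant rational map $Z\dashrightarrow M$. The main remaining difficulty is that a divisor of $Z$ could map to infinity. In \S\ref{sec_bounded}, we show that $\Omega$ would have to vanish along such a divisor. In \S\ref{sec_final}, we exclude this and complete the proof.

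\subsection{A boundedness criterion}\label{sec_bounded}

Let $P$ be the geometric generic fiber of $\Spec\widetilde\cC_\alpha\to\Spec\C[K/K_0]$. It is the relative character variety of $S'$ with generic monodromies $\lambda,\lambda^{-1}$, divided by the characters in $\Gamma'$ which are trivial at the punctures. It has dimension $d-2r$, and its good locus is smooth and symplectic. Let $\beta$ be the curve with monodromy $A_{g-1}$.

\begin{lemma}\label{lem_codim}
The normalization of $P$ has terminal singularities, and $\Omega'$ generates its canonical sheaf. The representations which are reducible on $S\setminus(\alpha\cup\beta)$ form a subset of codimension at least two in $P$.
\end{lemma}

\begin{proof}
Set $h=g-1\geq2$. On a surface of genus $h'$ with $k$ punctures, the irreducible $GL(n)$-local systems with given regular semisimple monodromies form a space of dimension $(2h'-2)n^2+2+k(n^2-n)$, if there are any. On $S'$, fixing the determinant lowers the dimension by $2h$.

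It follows that the sums of $m\geq2$ irreducible local systems of ranks $N_i$ have codimension
\[
2h\Big(N^2-\sum_iN_i^2\Big)-2(m-1)\geq6
\]
in $P$. An irreducible local system which is not good is induced from a cyclic cover of prime degree $\ell$. The cover is unramified at the punctures, since $\lambda$ is generic. These local systems have codimension at least $2hN^2(1-1/\ell)\geq8$.

So the complement of the good locus has codimension at least four. By Flenner's extension theorem \cite{Fl}, the normalization of $P$ has symplectic singularities. A symplectic variety which is smooth in codimension three is terminal \cite{Na}.

For the last assertion, we may work over the good locus and fix $A_g=\lambda$. The tuples $(A_i,B_i)_{i\leq h}$ for which $\Pi\lambda$ is conjugate to $\lambda$ form a subvariety of codimension $r$ in $G^{2h}$. If the representation is reducible on $S\setminus(\alpha\cup\beta)$, then the $2h-1$ matrices other than $B_h$ preserve a proper non-zero coordinate subspace. This condition has codimension at least $(2h-1)r\geq3r$ in $G^{2h}$. It therefore has codimension at least $2r$ in the subvariety.
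\end{proof}

\begin{lemma}\label{lem_bounded}
Let $v$ be a divisorial valuation, with value group $\Z$, of a finite extension of $\C(M)$. Suppose that $\nu_v(\Omega)\leq1$ and that $v\geq0$ on $\cC_\gamma$ for every curve $\gamma$. Then $v\geq0$ on $\cC$, and $\nu_v(\Omega)=1$.
\end{lemma}

\begin{proof}
Extend $v$, without rescaling, to a finite extension over which the generic representation $\rho$ into $SL(N)$ is defined and which contains the eigenvalues that we need. If $x$ is a loop disjoint from $\gamma$, then $\Tr(\rho(x))^N\in\cC_\gamma$. So all such traces are integral, and every curve is bounded at $v$.

Choose a system of three curves. Since $\nu_v(\Omega)<3/2$, one of them is generic at $v$, by Lemma \ref{lem_half}. After applying a mapping class, we may assume that it is $\alpha$.

Let $w$ be the restriction of $v$ to the fraction field of $\widetilde\cC_\alpha$. It is non-negative on $\widetilde\cC_\alpha$ and trivial on $\C[K/K_0]$, so it has a center on the generic fiber. The group $W$ acts faithfully on $\C[K/K_0]$. Hence $w$ is unramified over the fraction field of $\cC_\alpha$, and it takes values in $\Z$.

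Suppose that $w$ is non-trivial. Then $w=n\ord_E$ for a divisor $E$ and an integer $n\geq1$. Formula \eqref{eq_volume} with $k=1$ gives
\[
1\geq\nu_v(\Omega)\geq\nu_v(\omega_1\wedge\Omega')\geq n\big(1+\ord_E(\omega_1\wedge\Omega')\big)\,.
\]
The last factor is the log discrepancy of $E$ over the normalized generic fiber. By Lemma \ref{lem_codim}, $E$ is not exceptional. So the center of $w$ has codimension at most one, and this also holds if $w$ is trivial. By the second part of Lemma \ref{lem_codim}, the reduction of $\rho$ is absolutely irreducible on $\pi_1(S\setminus(\alpha\cup\beta))$.

On each of $\pi_1(S\setminus\alpha)$ and $\pi_1(S\setminus\beta)$, the representation $\rho$ is absolutely irreducible with integral traces, so it preserves a lattice. Both lattices are preserved by $\pi_1(S\setminus(\alpha\cup\beta))$. As the reduction on this group is irreducible, they are homothetic. Thus $\pi_1(S)$ preserves a lattice, and $v\geq0$ on $\cC$. Since $v$ has a center on the klt variety $M$, the integer $\nu_v(\Omega)$ is positive.
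\end{proof}

\subsection{Identification of the mirror}\label{sec_final}

We view $\Omega$ as a rational form on $Z$ by means of $j$.

\begin{lemma}\label{lem_normal}
The ring $R$ is a normal domain, $J=0$, and $j(\cC)\subset R$.
\end{lemma}

\begin{proof}
The valuation of a prime divisor on the normalization of $Z$ is non-negative on every $\cC_\gamma$. By Lemma \ref{lem_bounded}, it satisfies $\nu_v(\Omega)\geq1$. So $\Omega$ is regular in codimension one on that normalization.

Let $C=\Spec\widetilde R$. Let $C_1$ be the component which contains $Z\times\C^*$, and let $C_1^\nu$ be its normalization. The form $\Omega\wedge dz$ is regular along the divisors of $C_1^\nu$ on which $z\neq0$. It is also regular along the other divisors. Indeed, it equals $z\,\Omega\wedge\dlog z$, and $\Omega\wedge\dlog z$ has at most simple poles by \eqref{eq_volume}.

By Lemma \ref{lem_rees}(i), the canonical module of $C$ has a generator $\Omega_C$ of degree one. Its divisor on $C_1^\nu$ is minus the conductor. The ratio $(\Omega\wedge dz)/\Omega_C$ is therefore a regular function of degree zero on $C_1^\nu$, and so it is a non-zero constant. Hence the conductor is zero on $C_1^\nu$, and $\Omega\wedge dz$ has no zeros.

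So $C$ is regular at every point of codimension one of $C_1$. On the other hand, $C$ is connected and Cohen--Macaulay, and thus connected in codimension one. It follows that $C=C_1$, and $C$ is normal by Serre's criterion. Therefore $R$ is a normal domain. As $Z=\Spec R$ is contained in $\Spec R/J$, we have $J=0$.

Finally, every prime divisor of $\Spec R$ satisfies $\nu_v(\Omega)=1$. By Lemma \ref{lem_bounded}, the elements of $j(\cC)$ have no poles, and so they lie in $R$.
\end{proof}

We can now prove Theorem \ref{thm_intro}, in the following form.

\begin{thm}\label{thm_main}
The homomorphism $j\colon\C[M]\to R$ is a $\Mod(S)$-equivariant isomorphism, and the pairing $\langle ff'\rangle$ is non-degenerate. For every admissible compactification $(Y',D')$ of $U$, the linear map $\var_p\mapsto\var_p$ is an algebra isomorphism $R_{(Y',D')}|_{t=1}\simeq R$.
\end{thm}

\begin{proof}
The pairing is non-degenerate because $J=0$. The last assertion then follows from (M3) and \eqref{eq_principle}. The map $j$ is equivariant by the uniqueness in Proposition \ref{prop_j}. It remains to show that $j$ is surjective.

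The morphism $\Spec R\to M$ is dominant and generically finite. Let $M_1\subset M^\circ$ be the largest open subset over which it is finite and \'etale. This subset is non-empty and $\Mod(S)$-invariant. By Lemma \ref{lem_top}(ii), its complement has codimension at least two. By Lemma \ref{lem_top}(i), its preimage $\widehat M_1\subset\widehat M$ is its universal cover.

The preimage of $M_1$ in $\Spec R$ is connected, so it is $\widehat M_1/\Gamma_0$ for some subgroup $\Gamma_0\subset\Gamma$. This gives inclusions
\[
\cC\subset R\subset\C[\widehat M]^{\Gamma_0}\,.
\]
The last ring is integral over $R$ and has the same fraction field. As $R$ is normal, the two are equal.

Suppose that $\Gamma_0\neq\Gamma$. Then some non-zero class in $H_1(S,\Z/N)$ pairs trivially with $\Gamma_0$. It has the form $k[\gamma]$ for a curve $\gamma$ and an integer $0<k<N$. The function $f=\Tr(\rho(\gamma)^k)$ lies in $R\setminus\cC$, and $f^N\in\cC_\gamma$. But $\cC_\gamma=R_\gamma$ is integrally closed in $R$, by Lemma \ref{lem_rees}(ii) and equivariance. This is a contradiction. Hence $\Gamma_0=\Gamma$ and $R=\cC$.
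\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_family}]
Let $D_1,\dots,D_n$ be the components of $D$. They span $\Pic(Y)\otimes\Q$ by Lemma \ref{lem_top}(i). So the substitution $t^\beta=\prod_iz_i^{\beta\cdot D_i}$ defines a surjective homomorphism $(\C^*)^n\to\Spec\C[N_1(Y)]$. By (M1), the elements $\prod_iz_i^{-p(D_i)}\var_p$ multiply with the structure constants of $R_{(Y,D)}|_{t=1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_wilson}]
The first assertion is (M3) together with non-degeneracy. Regluing along $\alpha$ by $z^\xi$ replaces $B$ by $Bz^\xi$. The pair $(t,t')\in T\times T$ acts by $B\mapsto tBt'^{-1}$, so this is the action of the cocharacter $(0,-\xi)\in K$. Hence $p(\alpha,\xi)$ is the $W$-orbit of its class in $\Lambda/K_0$. By (T3) and \eqref{eq_casimir}, we have $\overline\theta_{(0,-\xi)}=\lambda^\xi$. The formula now follows from the definition of $\iota_\alpha$.
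\end{proof}

\end{document}
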